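\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=blue}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand*{\R}{\mathbb{R}}
\newcommand*{\Rn}{\mathbb{R}^n}
\newcommand*{\Zn}{\mathbb{Z}^n}
\newcommand*{\A}{\mathcal{A}}
\newcommand*{\divg}{\operatorname{div}}
\newcommand*{\tr}{\operatorname{tr}}
\DeclareMathOperator*{\osc}{osc}
\newcommand*{\ip}[2]{\left\langle #1,#2\right\rangle}

\title[Periodic quasi-linear equations]{Liouville theorems and gradient estimates for periodic quasi-linear equations in Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a $p$-Laplace equation with periodic measurable coefficients and potential has, at the bottom of its spectrum, a single positive entire solution up to a constant factor. We also classify the solutions with exponential bounds for positive Lipschitz potentials, and establish the Avellaneda--Lin Lipschitz estimate for degenerate and singular periodic equations. The results hold in every dimension, for all $1<p<\infty$, with no assumption on critical points.
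\end{abstract}

\maketitle

\section{Introduction}
This article deals with the symmetry of entire solutions of two quasi-linear elliptic equations in a periodic medium. Throughout, $n\ge2$, $1<p<\infty$, solutions are understood in the weak $W^{1,p}_{\text{loc}}$ sense, and periodic means $\Zn$-periodic. The first equation is the eigenvalue problem
\begin{align}\label{eq1}
-\divg\A(x,\nabla v)+V(x)v^{p-1}=\lambda v^{p-1},\quad v>0\ \text{ in }\Rn,
\end{align}
where $V\in L^\infty(\Rn)$ is periodic, and $\A(x,a)$ is measurable and periodic in $x$ and continuous in $a$. The model case is $\divg\A(x,\nabla v)=\Delta_pv$. The second is the equation without potential
\begin{align}\label{eq2}
\divg\A(x,\nabla u)=0,
\end{align}
whose solutions may change sign. We write $f\asymp g$ when $f/g$ lies between two positive constants.

\subsection{The periodic eigenfunction equation in $\Rn$}\,
\\ In \eqref{eq1} we assume that $\A=\frac1p\nabla_aF$, where $F(x,\cdot)\in C^1(\Rn)$ and $F(x,ta)=|t|^pF(x,a)$, and that
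\begin{align}\label{eqD}
D(a,b):=F(x,b)-F(x,a)-p\ip{\A(x,a)}{b-a}\asymp(|a|+|b|)^{p-2}|a-b|^2
\end{align}
uniformly in $x$. This covers $F=\ip{A(x)a}{a}^{p/2}$ for every periodic, measurable, bounded and uniformly positive definite symmetric matrix $A$. Set
\begin{align*}
\lambda_0:=\min\left\{\int_{(0,1)^n}\left(F(x,\nabla f)+V|f|^p\right)dx:\ f\text{ periodic},\ \int_{(0,1)^n}|f|^p\,dx=1\right\},
\end{align*}
and let $\phi$ be a positive minimizer. Then $\phi$ solves \eqref{eq1} with $\lambda=\lambda_0$, while Picone's identity \cite{AH} excludes positive entire solutions for $\lambda>\lambda_0$. Our main result is the positive Liouville theorem at $\lambda_0$.

\begin{theorem}\label{thm1}
Let $n\ge2$, $1<p<\infty$, let $F$ be as above and let $V\in L^\infty(\Rn)$ be periodic. Then every positive solution of \eqref{eq1} in $\Rn$ with $\lambda=\lambda_0$ is periodic and is given by $v=C\phi$ for some $C>0$.
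\end{theorem}

\noindent No growth condition is imposed on $v$. For linear equations this is a theorem of Agmon \cite{Ag}, on which the Martin boundary theory of periodic operators rests; see \cite{KP} and the survey \cite{Pin}. For constant $V$ it follows from the Harnack inequality \cite{Se}, \cite{Tr}. For $\Delta_p$ with $n=2\le p$ it can be read off from the criticality theory of \cite{PT}, \cite{PTT}. The positive Liouville theorems of \cite{FP} concern potentials decaying like $|x|^{-p}$. To our knowledge Theorem-\ref{thm1} is new for every $p\ne2$ and $n\ge3$, already for $\Delta_p$ with a smooth potential.

The difficulty comes from critical points. When $p=2$, division by $\phi$ removes the potential. When $p\neq2$, the quotient $v/\phi$ solves an equation of mixed growth, with a weight of the order of $|\nabla\phi|^{p-2}$ on its quadratic part. For $p>2$ every smooth positive periodic function is the ground state of some bounded potential, so this weight may vanish on open sets which disconnect $\Rn$. The other linear proof compares $v$ with its translates and uses the strong comparison principle. For $\Delta_p$ that principle is known when the source term $f(u)$ has a strict sign and $p>\frac32$ (see \cite{DS2}, \cite{Le}). However, $V-\lambda_0$ changes sign unless it vanishes identically.

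Theorem-\ref{thm1} shows that there is only one Martin kernel at the level $\lambda_0$.

\begin{corollary}\label{cor1}
Let $u$ be a positive solution of \eqref{eq1} with $\lambda=\lambda_0$ in the exterior of a ball. Then
\begin{align*}
\lim_{k\in\Zn,\ |k|\to\infty}\frac{u(x+k)}{u(k)}=\frac{\phi(x)}{\phi(0)}
\end{align*}
locally uniformly and in $W^{1,p}_{\text{loc}}(\Rn)$. In the case of $\Delta_p$ we also have $\nabla\log u(x)-\nabla\log\phi(x)\to0$ as $|x|\to\infty$.
\end{corollary}

\noindent Below $\lambda_0$ the relevant solutions are exponential. For $\xi\in\mathbb S^{n-1}$ and $\alpha>0$ we consider the problem
\begin{align}\label{eq3}
\begin{split}
&-\Delta_pv+V(x)v^{p-1}=\lambda v^{p-1}\text{ in }\Rn,\\
&C_1e^{\alpha\ip x\xi}\le v(x)\le C_2e^{\alpha\ip x\xi}\ \text{ for some }C_1,C_2>0.
\end{split}
\end{align}
Dutta and Thizy \cite[Theorem-1.1]{DT} proved that for $V=0$, $\lambda<0$ and $p<n$ the only solutions are the exponentials, and they deduced the form of the Martin kernels. They differentiate the equation and apply the strong maximum principle to the linearized operator. This uses invariance under all translations, and the fact that exponentials have no critical points. We extend their theorem to periodic potentials.

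\begin{theorem}\label{thm2}
Let $n\ge2$, $1<p<\infty$, let $V$ be Lipschitz and periodic, and let $\lambda<\min V$. For each $\xi\in\mathbb S^{n-1}$ there is exactly one $\alpha=\alpha_\lambda(\xi)>0$ for which \eqref{eq3} has a solution. The solution is unique up to a positive factor, and $v(x)=e^{\alpha\ip x\xi}\psi(x)$ with $\psi$ periodic.
\end{theorem}

\begin{remark}
For non-constant $V$ the range $\min V\le\lambda<\lambda_0$ is covered by neither theorem. We make no claim about it.
\end{remark}

\subsection{The periodic equation without potential}\,
\\ For \eqref{eq2} we need neither homogeneity nor a variational structure. We only assume that for some $\Lambda\ge1$ and $s\ge\max\{2,p\}$,
\begin{align}\label{eqA}
\begin{split}
&|\A(x,a)|\le\Lambda|a|^{p-1},\\
&\ip{\A(x,a)-\A(x,b)}{a-b}\ge\Lambda^{-1}(|a|+|b|)^{p-s}|a-b|^s.
\end{split}
\end{align}
The fields of the previous subsection satisfy \eqref{eqA} with $s=\max\{2,p\}$. The method behind Theorem-\ref{thm1} gives a gradient estimate which is uniform down to the scale of the period.

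\begin{theorem}\label{thm3}
Let $n\ge2$, $1<p<\infty$ and let $\A$ be periodic and satisfy \eqref{eqA}. There is $C=C(n,p,s,\Lambda)$ such that every solution $u$ of \eqref{eq2} in a ball $B_R=B_R(x_0)$ satisfies, for $1\le r\le R$,
\begin{align}\label{eqL}
\osc_{B_r}u\le C\frac rR\osc_{B_R}u,\qquad\frac1{|B_r|}\int_{B_r}|\nabla u|^p\,dx\le\frac C{|B_R|}\int_{B_R}|\nabla u|^p\,dx.
\end{align}
\end{theorem}

\noindent For example, let $c$ be a positive periodic $C^1$ function. Combining \eqref{eqL} with the local estimates of \cite{DiB}, \cite{To}, the solutions of $\divg\left(c(x/\varepsilon)|\nabla u_\varepsilon|^{p-2}\nabla u_\varepsilon\right)=0$ in $B_1$ satisfy
\begin{align*}
\sup_{B_{1/2}}|\nabla u_\varepsilon|\le C\osc_{B_1}u_\varepsilon\quad\text{with $C$ independent of }\varepsilon\in(0,1).
\end{align*}
For linear equations this is the estimate of Avellaneda and Lin \cite{AL}. For uniformly elliptic non-linear equations we refer to \cite{MS} and \cite{AS}. The usual proof transfers the $C^{1,\alpha}$ regularity of the homogenized equation, and in the degenerate case that regularity is not available. Koch and Sch\"affner \cite{KS} obtained large-scale $L^q$ estimates of the gradient, $q<\infty$, for degenerate and singular equations, and Lipschitz estimates for non-degenerate ones. Our proof does not involve the homogenized equation. If $\A$ is independent of $x$, then by scaling \eqref{eqL} holds for all $0<r\le R$. So \eqref{eqA} alone implies local Lipschitz continuity, which for the orthotropic $p$-Laplacian with $p\ge2$ is the result of \cite{BBLV}.

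The counterpart of Theorem-\ref{thm2} for \eqref{eq2} is the following; see \cite{MS} for the uniformly elliptic case.

\begin{corollary}\label{cor2}
Under the assumptions of Theorem-\ref{thm3}, let $u$ solve \eqref{eq2} in $\Rn$, with $u(x)=\ip x\xi+o(|x|)$ at infinity for some $\xi\in\Rn$. Then $u-\ip x\xi$ is periodic, and $\xi$ determines $u$ up to an additive constant.
\end{corollary}

\section{Main ideas for the proof of Theorem-\ref{thm1}}\label{sec2}
Given a positive solution $u$ and $k\in\Zn$, put
\begin{align}\label{eqm}
m(k):=\sup_{x\in\Rn}\log\frac{u(x+k)}{u(x)}.
\end{align}
Clearly $m(2k)\le2m(k)$. In the classical sliding argument, of which the proof in \cite{DT} is an infinitesimal version, equality comes from the strong maximum principle. We obtain it from a much weaker principle. The function $\log\frac{u(x+k)}{u(x)}-\frac12m(2k)$ cannot be positive at both $x$ and $x+k$, so its positivity set contains no large cube. We show that one solution cannot exceed another on such a set only, provided the solutions grow polynomially. The polynomial growth is proved separately, by a probabilistic use of Picone's identity.

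The first lemma is in the spirit of the comparison principles in narrow domains (see for instance \cite{FMS}), but it requires no smallness. The degeneracy of the equation costs a fixed power of the unknown in each use of the Caccioppoli inequality, and only finitely many uses are needed. Cubes are closed and have sides parallel to the axes, and $G^{p-s}|\nabla t|^s$ means $0$ where $G=0$.

\begin{lemma}\label{lemSV}
Let $s\ge p$, $K\ge1$, $\beta\in(0,1]$ and $R\ge1$. Let $t\in W^{1,p}_{\text{loc}}(B_R)$ be continuous with $0\le t\le1$, and let $G\ge|\nabla t|$ and $\omega>0$ be measurable in $B_R=B_R(0)$. Assume the following.
\begin{enumerate}[(i)]
\item In every unit cube $P\subset B_R$ the function $t$ has a zero, $[t]_{C^\beta(P)}\le K$, and $\int_PG^p\,dx\le K$.
\item $\omega(x)\le K(1+|x-y|)^K\omega(y)$ for $x,y\in B_R$.
\item For all $q\ge1$ and all Lipschitz $\eta\ge0$ with compact support in $B_R$,
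\begin{align}\label{eqC}
\int\omega\,\eta\,t^{q-1}G^{p-s}|\nabla t|^s\,dx\le K\int\omega\,t^qG^{p-1}|\nabla\eta|\,dx.
\end{align}
\end{enumerate}
Then $t(0)\le CR^{-\theta}$, where $C,\theta>0$ depend only on $n,p,s,K,\beta$.
\end{lemma}

\begin{proof}
Let $P\subset B_R$ be a cube of the integer grid and $\tau=\tau_P:=\max_Pt$. By (i), the sets $P\cap\{t\ge3\tau/4\}$ and $P\cap\{t\le\tau/4\}$ both have measure at least $c\tau^{n/\beta}$. For $\tilde t:=(t-\tau/2)_+$ the Poincar\'e and H\"older inequalities give
\begin{align*}
c\tau^{1+2n/\beta}&\le\int_P\int_P|\tilde t(x)-\tilde t(y)|\,dx\,dy\le C\|\nabla\tilde t\|_{L^p(P)}\\
&\le C\left(\int_PG^{p-s}|\nabla\tilde t|^s\,dx\right)^{\frac1s}\left(\int_PG^p\,dx\right)^{\frac1p-\frac1s}.
\end{align*}
Hence, with $N:=s(1+2n/\beta)$, which does not depend on $q$,
\begin{align}\label{eqP}
\int_Pt^{q-1}G^{p-s}|\nabla t|^s\,dx\ge c_q\tau_P^{q+N}.
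\end{align}
Set $I(q,r):=\sum_{P\subset B_r}\tau_P^q\sup_P\omega$, the sum being over cubes of the grid. Let $\ell>2\sqrt n$ and $r+\ell\le R$. In \eqref{eqC} take $\eta=1$ in $B_r$ and $\eta=0$ outside $B_{r+\ell/2}$, with $|\nabla\eta|\le2/\ell$. By \eqref{eqP}, (i) and (ii),
\begin{align*}
I(q+N,r)\le\frac{C_q}\ell\,I(q,r+\ell).
\end{align*}
Fix an integer $J\ge n+K+1$. As $t\le1$, we may assume that $R>4J\sqrt n$. Applying the last inequality $J$ times with $\ell=R/(2J)$, we find
\begin{align*}
\omega(0)\,t(0)^{1+JN}\le I(1+JN,R/2)\le CR^{-J}I(1,R)\le CR^{n+K-J}\omega(0).
\end{align*}
This proves the lemma with $\theta=1/(1+JN)$.
\end{proof}

\noindent In the rest of this section $\lambda=\lambda_0$. Subtracting $\lambda_0$ from $V$, we assume that $\lambda_0=0$. We take $s=\max\{2,p\}$ and omit the variable $x$ in $F$ and $\A$.

Let $u$ be a positive entire solution and $b=\nabla\log u$. Test \eqref{eq1} with $\Phi u^{1-p}$ and use $\ip{\A(b)}b=F(b)$. This gives
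\begin{align}\label{eqlog}
\int_{\Rn}\left(\ip{\A(b)}{\nabla\Phi}-(p-1)F(b)\Phi+V\Phi\right)dx=0
\end{align}
for all bounded $\Phi\in W^{1,p}(\Rn)$ with compact support. The local Harnack and H\"older estimates \cite{Se}, \cite{Tr}, and \eqref{eqlog} with $\Phi$ the $p$-th power of a cut-off function, show that
\begin{align}\label{eqloc}
[\log u]_{C^\beta(B_1(y))}\le C,\qquad\int_{B_1(y)}|\nabla\log u|^p\,dx\le C\quad\text{for all }y\in\Rn.
\end{align}
Here $C$ and $\beta\in(0,1)$ do not depend on $u$. These estimates allow exponential growth, which the next lemma rules out.

\begin{lemma}\label{lempoly}
There is $C$ such that every positive entire solution $u$ of \eqref{eq1} with $\lambda=\lambda_0$ satisfies
\begin{align*}
|\log u(x)-\log u(y)|\le C\log(2+|x-y|)\quad\text{for all }x,y\in\Rn.
\end{align*}
\end{lemma}

\begin{proof}
Let $w:=\log(u/\phi)$. By \eqref{eqloc} it is enough to estimate $w(x_0+k)-w(x_0)$ for $x_0\in\Rn$ and $k\in\Zn\setminus\{0\}$. The function $w_k:=w(\cdot+k)$ corresponds in the same way to the solution $u(\cdot+k)$. For $\gamma,\varepsilon\in(0,1]$ define
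\begin{align*}
T:=|w-w(x_0)|+|w_k-w_k(x_0)|,\qquad g:=e^{-\gamma T-\varepsilon|x-x_0|},\qquad f:=\phi g.
\end{align*}
By \eqref{eqloc}, $g$ is comparable to a constant on each unit ball, uniformly in all the parameters.

\smallskip
\noindent\textbf{Step-I:} We claim that for a small $\gamma$, independent of $u,k,x_0,\varepsilon$,
\begin{align}\label{eqg}
\int_{\Rn}|\nabla(g^p)|\,dx\le C\varepsilon^{1/s}\int_{\Rn}g^p\,dx.
\end{align}
Write $a=\nabla\log\phi$, $b=\nabla\log u$ and $c=\nabla\log f$. Since $f$ decays exponentially, \eqref{eqloc} and a cut-off argument allow us to take $\Phi=f^p$ in \eqref{eqlog}, both for $u$ and for $\phi$. This yields Picone's identity in the form
\begin{align}\label{eqPic}
E:=\int_{\Rn}\left(F(\nabla f)+Vf^p\right)dx=\int_{\Rn}f^pD(a,c)\,dx=\int_{\Rn}f^pD(b,c)\,dx<\infty.
\end{align}
Put $\mathcal N(t):=(|a|+t)^{p-2}t^2$. This function is increasing and doubling in $t$, and $\mathcal N(\gamma t)\le\gamma\mathcal N(t)$ for $\gamma\le1$. By \eqref{eqD} we have $D(a,a+e)\asymp\mathcal N(|e|)$ and
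\begin{align*}
D(a,b)\asymp\left||a|^{\frac{p-2}2}a-|b|^{\frac{p-2}2}b\right|^2.
\end{align*}
The second relation gives $D(a,b)\le C(D(a,c)+D(b,c))$. As $\nabla w=b-a$, it follows from \eqref{eqPic} that $\int f^p\mathcal N(|\nabla w|)\,dx\le CE$. The same holds for $w_k$. On the other hand $|c-a|=|\nabla\log g|\le\gamma|\nabla w|+\gamma|\nabla w_k|+\varepsilon$. Therefore
\begin{align*}
E\asymp\int_{\Rn}f^p\mathcal N(|\nabla\log g|)\,dx\le C\gamma E+C\varepsilon\int_{\Rn}f^p(1+|a|)^p\,dx.
\end{align*}
We fix $\gamma$ so that the first term on the right can be absorbed. The last integral is at most $C\int g^p\,dx$ by \eqref{eqloc}. Thus
\begin{align*}
\int_{\Rn}g^p\mathcal N(|\nabla\log g|)\,dx\le C\varepsilon\int_{\Rn}g^p\,dx.
\end{align*}
If $\tau\in(0,1]$ and $t\ge\tau(1+|a|)$, then $\mathcal N(t)\ge\frac12\tau^{s-1}t$. Hence $t\le\tau(1+|a|)+2\tau^{1-s}\mathcal N(t)$ for all $t\ge0$. Taking $t=|\nabla\log g|$ and $\tau=\varepsilon^{1/s}$ proves \eqref{eqg}.

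\smallskip
\noindent\textbf{Step-II:} Let $\nu$ be the probability measure with density proportional to $g^p$. By \eqref{eqg}, every measurable set $S$ satisfies
\begin{align*}
|\nu(S-k)-\nu(S)|\le C|k|\varepsilon^{1/s}\le\tfrac14,
\end{align*}
once we choose $\varepsilon=(C'|k|)^{-s}$ with $C'$ large. Since $g(x_0)=1$, the integral of $g^p$ is bounded below by a positive constant. Hence $\nu(\{T>h\})\le Ce^{-p\gamma h}\varepsilon^{-n}$. So there is $h\le C\log(2+|k|)$ for which $S:=\{T\le h\}$ has $\nu(S)\ge\frac34$.

Then $\nu(S-k)\ge\frac12$, and some point $x$ satisfies both $x\in S$ and $x+k\in S$. The first inclusion gives $|w(x+k)-w(x_0+k)|\le h$, and the second gives $|w(x+k)-w(x_0)|\le h$. Therefore $|w(x_0+k)-w(x_0)|\le2h$.
\end{proof}

\noindent Together the two lemmas give our substitute for the strong comparison principle. The test function below is a variant of that of D\'iaz and Sa\'a \cite{DSa}.

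\begin{lemma}\label{lemcomp}
Let $u,v$ be positive entire solutions of \eqref{eq1} with $\lambda=\lambda_0$. Suppose that, for some $L>0$, every cube of side $L$ contains a point where $v\le u$. Then $v\le u$ in $\Rn$.
\end{lemma}

\begin{proof}
Let $a=\nabla\log u$, $b=\nabla\log v$, $G=|a|+|b|$, $\mathcal B=\A(b)-\A(a)$ and $t=\min\{(\log(v/u))_+,1\}$. We subtract the identities \eqref{eqlog} for $v$ and $u$, with $\Phi=v^pt^q\eta$. Since $p\ip{\mathcal B}b-(p-1)(F(b)-F(a))=D(a,b)$, the result is
\begin{align*}
q\int v^p\eta\,t^{q-1}\ip{\mathcal B}{\nabla t}dx+\int\Phi\,D(a,b)\,dx=-\int v^pt^q\ip{\mathcal B}{\nabla\eta}dx.
\end{align*}
Here $D\ge0$, and almost everywhere $\nabla t$ equals $b-a$ or $0$. So \eqref{eqA} gives \eqref{eqC} with $\omega=v^p$.

Fix $x_0$ and change variables by $x=x_0+Ly$, which preserves \eqref{eqC}. Assumption (i) of Lemma-\ref{lemSV} follows from \eqref{eqloc} and the hypothesis, and (ii) follows from Lemma-\ref{lempoly}. The constants depend on $L$ but not on $R$. Letting $R\to\infty$ gives $t(x_0)=0$.
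\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem-\ref{thm1}]
Let $u$ be a positive solution and $k\in\Zn\setminus\{0\}$. By Lemma-\ref{lempoly}, the quantity \eqref{eqm} satisfies $|m(k)|\le C\log(2+|k|)$. The function $v:=e^{-m(2k)/2}u(\cdot+k)$ is again a solution, and
\begin{align*}
\frac{v(x)}{u(x)}\cdot\frac{v(x+k)}{u(x+k)}=e^{-m(2k)}\frac{u(x+2k)}{u(x)}\le1.
\end{align*}
Every cube of side $|k|$ contains a pair of points $x$, $x+k$, and hence a point where $v\le u$. By Lemma-\ref{lemcomp} we get $v\le u$, that is, $m(k)\le\frac12m(2k)$. Iterating,
\begin{align*}
m(k)\le2^{-j}m(2^jk)\le C2^{-j}\log(2+2^j|k|)\to0\quad\text{as }j\to\infty.
\end{align*}
Thus $u(\cdot+k)\le u$ for every $k\in\Zn$. Replacing $k$ by $-k$, we see that $u$ is periodic.

Finally let $C:=\min(u/\phi)$. This minimum is attained in every unit cube. So Lemma-\ref{lemcomp} gives $u\le C\phi$, and therefore $u=C\phi$.
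\end{proof}

\begin{proof}[Proof of Corollary-\ref{cor1}]
Let $|k_j|\to\infty$ and $u_j:=u(\cdot+k_j)/u(k_j)$. The estimates \eqref{eqloc} are local, so a subsequence converges locally uniformly to a positive function $u_\infty$ and is bounded in $W^{1,p}_{\text{loc}}$. Test the difference of the equations for $u_i$ and $u_j$ with $(u_i-u_j)\eta$, where $\eta$ is a cut-off function. By \eqref{eqA} and H\"older's inequality, the gradients form a Cauchy sequence in $L^p_{\text{loc}}$. Hence $u_\infty$ is an entire solution with $u_\infty(0)=1$, and $u_\infty=\phi/\phi(0)$ by Theorem-\ref{thm1}. The limit does not depend on the subsequence. For $\Delta_p$ the convergence holds in $C^1_{\text{loc}}$ by \cite{DiB}, \cite{To}, which gives the last assertion.
\end{proof}

\noindent We turn to Theorem-\ref{thm2}. The weight $v^p$ is now exponential, so the proof of Lemma-\ref{lemcomp} does not apply. Instead we move the contact point off the critical set, and show that the critical set does not separate $\Rn$.

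\begin{proof}[Proof of Theorem-\ref{thm2}]
Put $W:=V-\lambda$, $W_0:=\min W>0$, $W_1:=\max W$ and $h(x):=\ip x\xi$. The equation reads $\Delta_pv=Wv^{p-1}$. By the Harnack inequality and \cite{DiB}, \cite{To}, a positive solution satisfies $|\nabla\log v|\le C$ at distance at least $1$ from the boundary of its domain, and locally bounded families of solutions are relatively compact in $C^1_{\text{loc}}$. Solutions are $C^2$ near their non-critical points.

\smallskip
\noindent\textbf{Step-I:} We prove that exactly one exponent $\alpha$ is admissible. Let $d:=\sqrt n+1$ and $H:=\{h\le-d\}$. We first record a comparison principle. Suppose that $u,v$ are bounded positive solutions in $\{h<1-d\}$, that $v\to0$ uniformly as $h\to-\infty$, and that $v\le u$ on $\partial H$. Then $v\le u$ in $H$.

Indeed, for $\delta>0$ set $t=\min\{(v-u-\delta)_+,1\}$ and $G=|\nabla u|+|\nabla v|$ in $H$, and $t=G=0$ elsewhere. Test the difference of the equations with $t^q\eta$. The term containing $W$ has a favourable sign, so \eqref{eqC} holds with $\omega=1$. The function $t$ is Lipschitz and supported in a slab, so it has a zero in every sufficiently large cube. After rescaling, Lemma-\ref{lemSV} gives $t\equiv0$, and we let $\delta\to0$.

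Define $\alpha_i>0$ by $(p-1)\alpha_i^p=W_i$. Then $e^{\alpha_1h}\le e^{\alpha_0h}$ are a sub-solution and a super-solution in $\{h<0\}$. Solving Dirichlet problems on an exhaustion of $\{h<0\}$, we obtain a solution $U$ between them. Set $\mu(T):=U(-(T+d)\xi)$ for $T\ge0$.

If $j\in\Zn$ and $|h(j)|\le\sqrt n$, then $U(\cdot+j)\asymp U$ on $\partial H$. By comparison the same holds in $H$, uniformly in $j$. With the Harnack inequality, this gives $U(x)\asymp\mu(-h(x))$ in $\{h\le-1\}$. Now let $T\ge0$ and choose $j\in\Zn$ with $|j+T\xi|\le\sqrt n$. Then $U(\cdot+j)\asymp\mu(T)U$ on $\partial H$, and hence in $H$. Consequently
\begin{align*}
\mu(T+T')\asymp\mu(T)\mu(T')\quad\text{uniformly for }T,T'\ge0.
\end{align*}
It follows that $\lim_{i\to\infty}2^{-i}\log\mu(2^iT)$ exists, is additive in $T$, and stays within a bounded distance of $\log\mu(T)$. Being locally bounded, it is linear. So $U\asymp e^{\alpha h}$ in $H$ for some $\alpha\in[\alpha_0,\alpha_1]$.

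Write $\mathcal T_jv:=e^{-\alpha h(j)}v(\cdot+j)$ for $j\in\Zn$. A limit of $\mathcal T_jU$ along a sequence with $h(j)\to-\infty$ solves \eqref{eq3}. Conversely, a solution of \eqref{eq3} with any positive exponent is comparable to $U$ on $\partial H$, and hence in $H$. Its exponent therefore equals $\alpha$.

\smallskip
\noindent\textbf{Step-II:} We claim that if $v$ solves \eqref{eq3}, then every component $\Omega$ of $\{\nabla v\ne0\}$ is dense in $\Rn$. Let $\chi$ be smooth, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. The function $\chi_\varepsilon:=\mathbf 1_\Omega\,\chi(|\nabla v|/\varepsilon)$ is $C^1$. By Lemma-\ref{lemhess} of the Appendix,
\begin{align}\label{eqchi}
(|\nabla v|+|\nabla v|^{p-1})|\nabla\chi_\varepsilon|\le C(1+|\nabla v|^{p-2})|\nabla^2v|\,\mathbf 1_{\{\varepsilon\le|\nabla v|\le2\varepsilon\}}\to0\ \text{ in }L^1_{\text{loc}}.
\end{align}

We first show that $v$ is unbounded on every component $\Omega$. Testing the equation with $\chi_\varepsilon\eta$ and using \eqref{eqchi}, we get
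\begin{align*}
W_0\int_\Omega v^{p-1}\eta\,dx\le\int_\Omega|\nabla v|^{p-1}|\nabla\eta|\,dx\le C\int_\Omega v^{p-1}|\nabla\eta|\,dx
\end{align*}
for Lipschitz $\eta\ge0$ with compact support. If $v$ were bounded on $\Omega$, this would extend to $\eta=e^{-\delta|x|}$, which is impossible for small $\delta$.

Next, by \eqref{eqchi} the curl of $\chi_\varepsilon\nabla v$ tends to $0$ in $L^1_{\text{loc}}$. So the continuous field $\mathbf 1_\Omega\nabla v$ is the gradient of some $v_1\in C^1(\Rn)$. Suppose that $\Rn\setminus\overline\Omega$ is non-empty, and let $O$ be one of its components. Then $v_1$ is constant on $\overline O$, the function $v-v_1$ is constant on $\overline\Omega$, and $\partial O\subset\partial\Omega$. Hence $v$ is constant and $\nabla v=0$ on $\partial O$.

By the lower bound in \eqref{eq3}, some half-space $\{h>T\}$ does not meet $\partial O$. It is therefore disjoint from $O$ or from $\Omega$. By the upper bound, $v$ is bounded on $O$ or on $\Omega$. The second alternative has been excluded. As $W>0$, the function $v$ is not constant on $O$, so $O$ contains a whole component of $\{\nabla v\neq0\}$. This excludes the first alternative and proves the claim.

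\smallskip
\noindent\textbf{Step-III:} Let $u,v$ solve \eqref{eq3} and put $M:=\sup\log(v/u)$. Let $\mathcal H$ be the closure of $\{(\mathcal T_ju,\mathcal T_jv):j\in\Zn\}$ in $C^1_{\text{loc}}$. This is a compact set of pairs $(\bar u,\bar v)$ of solutions of \eqref{eq3} with $\bar v\le e^M\bar u$, and it is invariant under each $\mathcal T_j$. We claim that
\begin{align}\label{eqtouch}
\bar v\equiv e^M\bar u\quad\text{for some }(\bar u,\bar v)\in\mathcal H.
\end{align}
We double the variables, as in the theory of viscosity solutions \cite{CIL}, \cite{JLM}. Let $p'=\frac p{p-1}$, $q:=p'+2$ and $L\ge1$. Consider
\begin{align*}
\Psi:=\log\bar v(x)-\log\bar u(y)-L|x-y|^q,\qquad(\bar u,\bar v)\in\mathcal H,\quad x,y\in\Rn.
\end{align*}
We have $\sup\Psi\ge M$ and $\Psi\le M+C|x-y|-L|x-y|^q$. By invariance and compactness, the supremum is attained at some $(\bar u,\bar v,x,y)$ with $x\in[0,1]^n$ and $|x-y|^{q-1}\le C/L$.

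Moreover $x\ne y$. Otherwise $\bar v\le\bar v(x)+C_L|\cdot-x|^q$ near $x$. But for small $c>0$ we have $\Delta_p(c|\cdot-x|^{p'})=n(cp')^{p-1}\le\Delta_p\bar v$ in $B_1(x)$. The weak comparison principle then gives $\max_{\partial B_r(x)}\bar v\ge\bar v(x)+cr^{p'}$ for $r\le1$, which contradicts $q>p'$.

Put $\delta:=|x-y|>0$. At the maximum,
\begin{align*}
\nabla\log\bar v(x)=\nabla\log\bar u(y)=\zeta:=qL\delta^{q-2}(x-y)\ne0.
\end{align*}
The Hessians $X=\nabla^2\log\bar v(x)$ and $Y=\nabla^2\log\bar u(y)$ therefore exist, and
\begin{align*}
\ip{Xe}e-\ip{Ye'}{e'}\le(q-1)\frac{|\zeta|}\delta|e-e'|^2\quad\text{for all }e,e'\in\Rn.
\end{align*}
Let $A:=\text{Id}+(p-2)|\zeta|^{-2}\zeta\otimes\zeta$ and $\tau>0$. We take $e'=A^{1/2}e_i$ and $e=(1+\tau)e'$, and sum over $i$. The equation gives $|\zeta|^{p-2}\tr(AX)=W(x)-(p-1)|\zeta|^p$, and likewise for $Y$ at $y$. Hence
\begin{align*}
(1+\tau)^2\left(W(x)-(p-1)|\zeta|^p\right)-\left(W(y)-(p-1)|\zeta|^p\right)\le C\tau^2\frac{|\zeta|^{p-1}}\delta.
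\end{align*}
If $(p-1)|\zeta|^p\le W_0/2$, the left side is at least $\tau W_0-\delta\operatorname{Lip}W$. The choice $\tau=(1+\operatorname{Lip}W)\delta/W_0$ then gives $1\le C|\zeta|^{p-1}$. So in all cases $|\zeta|\ge c_0$, with $c_0>0$ independent of $L$.

Letting $L\to\infty$, we obtain $(\bar u,\bar v)\in\mathcal H$ and a point $x$ with $\bar v(x)=e^M\bar u(x)$ and $\nabla\bar v(x)\ne0$. Near any such point, $e^M\bar u-\bar v\ge0$ solves a linear uniformly elliptic equation with bounded coefficients, so it vanishes there by the strong maximum principle. It therefore vanishes on a component of $\{\nabla\bar v\ne0\}$, and Step-II gives \eqref{eqtouch}.

\smallskip
\noindent\textbf{Step-IV:} Let $u$ solve \eqref{eq3}, and apply \eqref{eqtouch} with $v=\mathcal T_ku$. We get a solution $\bar u$ of \eqref{eq3} with $\mathcal T_k\bar u=e^M\bar u$. Iterating this identity and using the bounds in \eqref{eq3}, we find $M=0$. So $\mathcal T_ku\le u$ for all $k\in\Zn$, which means that $e^{-\alpha h}u$ is periodic. Consequently, for any two solutions $u,v$ the set $\mathcal H$ consists of the single pair $(u,v)$, and \eqref{eqtouch} gives $v=e^Mu$.
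\end{proof}

\noindent The proof of Theorem-\ref{thm3} is a local and quantitative form of the inequality $m(k)\le\frac12m(2k)$.

\begin{proof}[Proof of Theorem-\ref{thm3}]
We may take $x_0=0$. The conditions \eqref{eqA} are invariant under translations and under rescaling of $x$ and $u$. By \cite{Se}, \cite{Tr}, there is $\beta\in(0,1)$ such that, for concentric balls in the domain of $u$ and $\rho\le r$,
\begin{align}\label{eqDG}
\osc_{B_\rho}u\le C\left(\frac\rho r\right)^\beta\osc_{B_r}u,\qquad\int_{B_{r/2}}|\nabla u|^p\,dx\le Cr^{n-p}\left(\osc_{B_r}u\right)^p.
\end{align}
We write $\delta_ku:=u(\cdot+k)-u$.

\smallskip
\noindent\textbf{Step-I:} There are $C_0,C,\theta>0$ with the following property. Let $k\in\Zn\setminus\{0\}$, $\ell\ge C_0|k|$ and $M>0$. Let $u$ solve \eqref{eq2} in $B_{2\ell}(y)$, with $\osc_Bu\le M|k|$ for all balls $B\subset B_{2\ell}(y)$ of radius $|k|$. Then
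\begin{align}\label{eqdbl}
\delta_ku(y)\le\frac12\sup_{B_\ell(y)}\delta_{2k}u+CM|k|\left(\frac{|k|}\ell\right)^\theta.
\end{align}
To see this, denote the first term on the right by $m$. For $z\in B_{\ell/|k|}$ set
\begin{align*}
U(z):=\frac{u(y+|k|z)}{M|k|},\qquad\tilde U(z):=\frac{u(y+k+|k|z)-m}{M|k|}.
\end{align*}
By periodicity, $U$ and $\tilde U$ solve the same equation, with the structure \eqref{eqA}. Let $t:=\min\{(\tilde U-U)_+,1\}$ and $G:=|\nabla U|+|\nabla\tilde U|$. Testing the difference of the equations with $t^q\eta$ gives \eqref{eqC} with $\omega=1$.

Since $\delta_ku(x)+\delta_ku(x+k)\le2m$ in $B_\ell(y)$, the function $t$ has a zero in every unit cube of $B_{\ell/|k|}$. The other bounds in (i) follow from \eqref{eqDG}. So Lemma-\ref{lemSV} gives $t(0)\le C(|k|/\ell)^\theta$. This is less than $1$ if $C_0$ is large, and \eqref{eqdbl} follows.

\smallskip
\noindent\textbf{Step-II:} For $r\in\{1,2,4,\dots\}$ and $r\le\rho<R-r$ define
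\begin{align*}
\Gamma(r,\rho):=\frac1r\sup\left\{\delta_ku(x):\ x\in B_\rho,\ k\in\{\pm re_1,\dots,\pm re_n\}\right\}\ge0.
\end{align*}
These differences control the oscillation, by an argument of Moser \cite{Mo}. By \eqref{eqDG} we can fix an integer $N$ such that the cubes $P=y+[-r,r]^n$ and $P^*=y+[-Nr,Nr]^n$ satisfy $\osc_Pu\le\frac12\osc_{P^*}u$. Every point of $P^*$ is joined to a point of $P$ by at most $nN$ steps $\pm re_i$ inside $P^*$. If $P^*\subset B_\rho$, this gives $\osc_{P^*}u\le\osc_Pu+2nNr\Gamma(r,\rho)$, and hence
\begin{align}\label{eqMo}
\osc_Pu\le2nNr\,\Gamma(r,\rho).
\end{align}

Let $\kappa>0$ be small, $r\le\kappa R$, $\ell:=\sqrt{rR}$ and $R/2\le\rho\le\frac34R-3\ell$. By \eqref{eqMo} at the scale $2r$, Step-I applies at every $y\in B_\rho$, with $k=\pm re_i$ and any $M>4nN\Gamma(2r,\rho+3\ell)$. Therefore
\begin{align*}
\Gamma(r,\rho)\le\left(1+C\left(\frac rR\right)^{\theta/2}\right)\Gamma\left(2r,\rho+3\sqrt{rR}\right).
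\end{align*}
Fix $\kappa$ so small that the sum of $3\sqrt{rR}$ over the dyadic $r\le\kappa R$ is at most $R/4$. The product of the factors above is bounded. We iterate up to the first dyadic $r_*>\kappa R$ and obtain
\begin{align*}
\Gamma(r,R/2)\le C\,\Gamma\left(r_*,\tfrac34R\right)\le\frac CR\osc_{B_R}u\qu\text{ for all dyadic }r\le\kappa R.
\end{align*}
With \eqref{eqMo} this gives the first estimate in \eqref{eqL} for $r\le\kappa R/2$. For larger $r$ it is trivial.

The second estimate is trivial for $r>R/4$. For $r\le R/4$ it follows from \eqref{eqDG}, the first estimate in $B_{R/2}$, and the bound $\left(\osc_{B_{R/2}}u\right)^p\le CR^{p-n}\int_{B_R}|\nabla u|^p\,dx$. The latter is the local boundedness estimate of \cite{Se} combined with the Poincar\'e inequality.
\end{proof}

\begin{proof}[Proof of Corollary-\ref{cor2}]
Letting $R\to\infty$ in \eqref{eqL}, we find $M>0$ such that $\osc_{B_r(y)}u\le Mr$ for all $y\in\Rn$ and $r\ge1$. Fix $y\in\Rn$, $k\in\Zn\setminus\{0\}$ and a small $\kappa>0$. For an integer $J\ge1$ put $R:=2^J|k|/\kappa$.

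We apply \eqref{eqdbl} successively to the vectors $2^jk$, with $\ell_j=(2^j|k|R)^{1/2}$, for $0\le j<J$. Since $\sum_j\ell_j\le C\sqrt\kappa R\le R$, we get
\begin{align*}
\delta_ku(y)\le2^{-J}\sup_{B_R(y)}\delta_{2^Jk}u+CM|k|\kappa^{\theta/2}.
\end{align*}
As $J\to\infty$ with $\kappa$ fixed, the first term tends to $\ip k\xi$. Letting then $\kappa\to0$ gives $\delta_ku\le\ip k\xi$. Replacing $k$ by $-k$ we obtain equality, so $u-\ip x\xi$ is periodic.

The difference of two such solutions is periodic. Using it as a test function on the torus, we see from \eqref{eqA} that it is constant.
\end{proof}

\section{Appendix}
\subsection{Integrability of the second derivatives}
The following fact was used in \eqref{eqchi}. For $p>2$ the argument is that of Damascelli and Sciunzi \cite{DS1}. We include it because our right hand side depends on $x$.

\begin{lemma}\label{lemhess}
Let $v\in C^1(\Rn)$ solve $\Delta_pv=f$, where $f$ is positive and locally Lipschitz. Then $(1+|\nabla v|^{p-2})|\nabla^2v|$ is integrable on $B\cap\{\nabla v\ne0\}$ for every ball $B$.
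\end{lemma}

\begin{proof}
By \cite{CM}, $\Delta_pv\in L^2_{\text{loc}}$ implies that $\sigma:=|\nabla v|^{p-2}\nabla v\in W^{1,2}_{\text{loc}}$. On $\{\nabla v\ne0\}$ we have $|\nabla\sigma|\asymp|\nabla v|^{p-2}|\nabla^2v|$. If $p\le2$, then $|\nabla v|^{p-2}$ is bounded below on $B$ by a positive constant, and the proof is complete.

Let $p>2$ and let $\eta\ge0$ be a cut-off function. Put $v_e:=v(\cdot+e)$ for $|e|\le1$. We test the difference of the equations for $v_e$ and $v$ with $(v_e-v)\eta^2$. Since $v$ and $f$ are locally Lipschitz,
\begin{align*}
\int\eta^2(|\nabla v_e|+|\nabla v|)^{p-2}|\nabla v_e-\nabla v|^2\,dx\le C|e|^2.
\end{align*}
Hence $Z:=|\nabla v|^{\frac{p-2}2}\nabla v\in W^{1,2}_{\text{loc}}$. Let $\gamma:=\frac{2(p-2)}p$, so that $|Z|^\gamma=|\nabla v|^{p-2}$ and $|\sigma|=|Z|^{1+\gamma/2}$. Testing the equation with $(|Z|+\varepsilon)^{-\gamma}\eta^2$ gives
\begin{align*}
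\int f(|Z|+\varepsilon)^{-\gamma}\eta^2\,dx\le\gamma\int(|Z|+\varepsilon)^{-\gamma/2}|\nabla Z|\,\eta^2\,dx+2\int|\nabla v|\,\eta|\nabla\eta|\,dx.
\end{align*}
The function $f$ has a positive lower bound on the support of $\eta$. Using Young's inequality and letting $\varepsilon\to0$, we obtain $|Z|^{-\gamma}\in L^1_{\text{loc}}$. Finally $|\nabla^2v|\le C|Z|^{-\gamma/2}|\nabla Z|$ on $\{\nabla v\ne0\}$, and the right side is locally integrable.
\end{proof}

\end{document}
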